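\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\PSD}[1]{\mathcal{S}^{#1}_+}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\eps}{\varepsilon}
\newcommand{\distP}{\ell_{\mathrm{poly}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\newtheorem{definition}{Definition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem*{remark}{Remark}

\title{Approximate Lifts and Distance to Polyhedrality}
\author{Claude}
\date{Autonomous unpublished manuscript}

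\begin{document}
\maketitle

\begin{abstract}
Ben-Tal and Nemirovski showed that, with extra variables, a Lorentz cone can be approximated to accuracy $\eps$ by $O(\log(1/\eps))$ linear inequalities. We prove that this fails for the next cones in order of difficulty, even in fixed dimension. Our main result is that the smallest semidefinite description of an $\eps$-approximation of the cone of nonnegative quartic forms in $n\geq 41$ variables has size $(1/\eps)^{\Theta(n)}$, for every $\eps$ below an inverse polynomial in $n$. The same holds for separable quantum states. Thus no semidefinite hierarchy improves on sums of squares, or on a grid, by more than a constant factor in the exponent. We also show that, for every $n\geq3$, approximating the $n\times n$ positive semidefinite cone by polyhedral, Lorentz or semidefinite blocks of smaller distance to polyhedrality requires size at least a power of $1/\eps$. In contrast, the completely positive cone has semidefinite approximations of size polylogarithmic in $1/\eps$.
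\end{abstract}

\section{Introduction}
Consider a conic linear program
\begin{equation}\label{eq:D}
\sup_y\ \ip{b}{y}\quad\text{subject to}\quad c-\mathcal{A}^*y\in\Cc, \tag{D}
\end{equation}
where $\Cc$ is a closed convex cone. Louren\c{c}o, Muramatsu and Tsuchiya \cite{LMT} measured how badly \eqref{eq:D} can behave by the \emph{distance to polyhedrality} $\distP(\Cc)$. It is $0$ for polyhedral cones, $1$ for Lorentz cones and $n-1$ for the positive semidefinite cone $\PSD{n}$. They proved that facial reduction over a direct product needs at most one step more than the sum of the distances of the factors. They also treated the doubly nonnegative cone, whose role is to stand in for the harder completely positive cone.

This suggests avoiding a hard cone altogether. We add variables, accept an error $\eps$, and replace $\Cc$ by a projection of a section of a simpler cone. Very small values of $\eps$ matter here, because an ill-posed problem may only satisfy an error bound with a tiny H\"older exponent \cite{Sturm}. For Lorentz cones the replacement is cheap: a fixed Lorentz cone has polyhedral approximations of size $O(\log(1/\eps))$ \cite{BN}. In this paper we ask whether semidefinite programming can be reduced in the same way to cones closer to polyhedrality, and whether polynomial optimization can be reduced in the same way to semidefinite programming. Both answers are negative.

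Two kinds of obstruction were known. The first concerns $\eps=0$. Fawzi \cite{Fawzi19} proved that $\PSD{3}$ has no exact description by Lorentz cones. Averkov \cite{Averkov} extended this to $\PSD{n}$ and blocks of order less than $n$, and Saunderson \cite{Saunderson} to cones with short chains of faces. Scheiderer \cite{Scheiderer} proved that a cone of nonnegative forms has no exact semidefinite description unless all its members are sums of squares. There are similar theorems for separable states \cite{FawziSep}, copositive matrices \cite{BKT} and some hyperbolicity cones \cite{OpenAI}. The second kind of obstruction lets the dimension grow, see \cite{BFPS,FawziPoly,SP} for $\PSD{n}$ and \cite{LRS,HNW} for semidefinite descriptions. To our knowledge, none of these results rules out size polylogarithmic in $1/\eps$ for a fixed cone. Nor does the lack of an exact description rule it out, as we show for the completely positive cone.

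Our main result, Theorem \ref{theo:main}, says that a semidefinite $\eps$-approximation of the cone of nonnegative quartic forms in $n\geq41$ variables has size at least
\[
(n^C\eps)^{-(n-40)/16},
\]
where $C$ is an absolute constant. A grid gives the upper bound $(n^C/\eps)^{(n-1)/2}$. Theorem \ref{theo:blocks} says that lowering the distance to polyhedrality of $\PSD{n}$ by just one costs a power of $1/\eps$, for every $n\geq3$. Among semidefinite cones, the step from $\distP=1$ to $\distP=0$ is therefore the only cheap one. Table \ref{table} collects the bounds.

\begin{table}[ht]
\centering
\begin{tabular}{l|l|l}
Cone & Blocks allowed & Size\\ \hline
Lorentz & polyhedral & $\Theta(\log(1/\eps))$, see \cite{BN}\\
$\PSD{n}$, $n\geq3$ & polyhedral & $(1/\eps)^{\Theta(n)}$\\
$\PSD{n}$, $n\geq3$ & Lorentz, $\PSD{n-1}$ & $\Omega(\eps^{-1/(6n^2)})$\\
completely positive & semidefinite & $O(\log^n(1/\eps))$\\
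nonnegative quartics, $n\geq41$ & semidefinite & $(1/\eps)^{\Theta(n)}$\\
separable on $\mathbb{C}^n\otimes\mathbb{C}^n$, $n\geq41$ & semidefinite & $(1/\eps)^{\Theta(n)}$
\end{tabular}
\caption{Smallest size of an $\eps$-approximation, for fixed $n$ and $\eps\to0$.}\label{table}
\end{table}

The main proof has two phases. A small description gives a factorization of the values $g(p)$ as inner products of positive semidefinite matrices, but these matrices may depend wildly on $g$ and $p$. In the first phase we average them over extra variables. This leaves the inner products unchanged and makes \emph{both} factors close to polynomials. In the second phase we show that polynomial factorizations do not exist, however large the matrices are.

Composing a hard function with inner products is a familiar device in communication complexity. It was used for linear programs in \cite{KMR}, and Fourier estimates for inner products of bounded dimension appear in \cite{HHL}. Looking at the leading form at a zero is Scheiderer's idea \cite{Scheiderer}. What we add is the two-sided smoothing and an obstruction that does not depend on the size.

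Section \ref{sec:not} contains the definitions. Sections \ref{sec:smooth} and \ref{sec:poly} carry out the two phases. In Section \ref{sec:main} we prove the lower bounds and discuss their tightness, and in Section \ref{sec:app} we give two applications. Appendix \ref{app:fact} proves the standard facts on factorizations, and Appendix \ref{app:cp} treats the completely positive cone.

\section{Notation and Preliminaries}\label{sec:not}
Our cones have the form $\Cc=\{g\in V\mid g\geq0\text{ on }\Omega\}$, where $V$ is a space of functions on a compact set $\Omega$ and contains the constants. We consider three cases.
\begin{enumerate}
\item $\PSD{n}$, where $V$ consists of the quadratic forms on the unit sphere of $\R^n$.
\item $\Pc_n$, where $V$ consists of the quartic forms on that sphere.
\item $\Wc_n$, where $V$ consists of the functions $\ip{u\otimes v}{W(u\otimes v)}$ of two unit vectors $u,v\in\mathbb{C}^n$, with $W$ Hermitian. The dual of $\Wc_n$ is generated by the separable states.
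\end{enumerate}
We write $\bar g$ for the mean of $g$ under the uniform measure and $D=\dim V\leq n^4$. By symmetry, the squares of an orthonormal basis of $V$ add up to the constant $D$. Hence $\norm{g}_\infty^2\leq D\,\overline{g^2}$, which gives
\begin{equation}\label{eq:mean}
\norm{g}_\infty\leq D\bar g\qquad\text{for } g\in\Cc.
\end{equation}

Throughout, $\K=\PSD{s_1}\times\dots\times\PSD{s_r}$ is regarded as a cone of block diagonal matrices. Its \emph{size} is $s=\sum s_i\geq1$. It is polyhedral when every $s_i$ is $1$.

\begin{definition}
A convex cone $\Cc'\subseteq V$ has a \emph{$\K$-lift} if there is a linear subspace $\Lc$ such that $\Cc'=\{g\mid (g,X)\in\Lc\text{ for some }X\in\K\}$. For $0<\eps\leq1$, we call $\Cc'$ an \emph{$\eps$-approximation} of $\Cc$ if
\[
g\in\Cc\ \Rightarrow\ g+\eps\bar g\in\Cc',\qquad\qquad g\in\Cc'\ \Rightarrow\ g+\eps\bar g\in\Cc.
\]
\end{definition}
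Both inner and outer approximations are allowed, and the coefficients defining $\Lc$ are arbitrary real numbers.

A \emph{$\K$-factorization with error $\eta$} of a function $M(p,q)$ is a pair of $\K$-valued maps $A,B$ such that $|\ip{A(p)}{B(q)}-M(p,q)|\leq\eta$ for all $p,q$. It is \emph{simple} if $A$ and $B$ are Borel and take finitely many values. The next result is a version of the factorization theorems in \cite{Yannakakis,GPT} and of the rescaling in \cite{BDP}. Its proof is in Appendix \ref{app:fact}.

\begin{proposition}\label{prop:fact}
The following hold.
\begin{enumerate}[label=(\roman*)]
\item If a cone has a $\K$-lift, so does its dual.
\item If an $\eps$-approximation of $\Cc$ has a $\K$-lift, there are $A:\Omega\to\K$ and $B:\Cc\to\K$ with $\ip{A(p)}{B(g)}=g(p)+(2\eps+\eps^2)\bar g$.
\item If a continuous function on a product of compact metric spaces has a $\K$-factorization with error $\eta>0$, it has a simple one with error $2\eta$.
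\item If $A,B$ are simple and all their inner products are at most $R$, they can be changed, keeping the inner products, so that $\tr A\leq s$ and $\tr B\leq R$.
\end{enumerate}
\end{proposition}

Let $Q=[-1,1]^d$ and let $\varphi$ be a polynomial of degree at most $k$ on $\R^d$. Markov's inequality \cite{BE} states that
\[
\sup_Q\norm{\partial_j\varphi}\leq k^2\sup_Q\norm{\varphi}.
\]
It holds for values in any normed space, as one sees by applying linear functionals. If $\varphi$ is scalar and nonnegative on $Q$, then
\begin{equation}\label{eq:nik}
\sup_Q\varphi\leq(k+1)^{2d}\cdot(\text{mean of $\varphi$ on $Q$}).
\end{equation}
This is proved like \eqref{eq:mean}, since the squares of the orthonormal Legendre polynomials of degree at most $k$ add up to at most $(k+1)^2$.

Finally, Choi \cite{Choi} proved that the form
\begin{equation}\label{eq:choi}
f(a,b)=\sum_{i=1}^3a_i^2b_i^2+2\sum_{i=1}^3a_i^2b_{i+1}^2-\sum_{i\neq j}a_ia_jb_ib_j\qquad(b_4=b_1)
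\end{equation}
is nonnegative on $\R^6$ and is not a sum of squares of polynomials.

\section{Smoothing a Factorization}\label{sec:smooth}
Fix a nonnegative form $f$ of degree $\nu$ on $\R^d$. In this section and the next, $C$ denotes constants that depend only on $f$. For $k\geq1$, let $m=2k+d+1$ and
\begin{equation}\label{eq:M}
M_k\big((y,x,x'),(z,U,U')\big)=f(y-z+Ux+U'x'),
\end{equation}
where $y,z\in(m+1)Q$, $x,x'\in[-1,1]^m$ and $U,U'\in[-1,1]^{d\times m}$.

\begin{proposition}\label{prop:smooth}
Suppose $M_k$ has a simple $\K$-factorization with error $\eta\leq1$, where $\K$ has size $s$. Let $0<h\leq1$ and $w=sh^k$. Then $f(y-z)$ has a $\K$-factorization on $Q\times Q$ whose factors are polynomials of degree less than $k$, with error at most
\[
h^{-\nu}\big(\eta+Cm^{d+\nu}(w+w^2)\big).
\]
\end{proposition}
\begin{proof}
By Proposition \ref{prop:fact}(iv) we may assume $\tr A\leq s$ and $\tr B\leq Cm^\nu$. The same bounds then hold for the Frobenius norm, which we use throughout this proof. Extend $A$ and $B$ by zero to all $y,z\in\R^d$. For fixed $x$ and $U'$, define
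\[
A_0(y)=\E_{x'}A(y-U'x',x,x'),\qquad B_0(z)=\E_UB(z+Ux,U,U'),
\]
where all expectations are uniform over the boxes above. If $y,z\in Q$, the shifted arguments lie in $(m+1)Q$, and the shifts cancel in \eqref{eq:M}. Therefore $A_0,B_0$ take values in $\K$, obey the same trace bounds, and
\begin{equation}\label{eq:avg}
|\ip{A_0(y)}{B_0(z)}-f(y-z)|\leq\eta\qquad(y,z\in Q).
\end{equation}

We now show that $A_0$ and $B_0$ are smooth for some choice of $(x,U')$. If $\varphi$ maps $[-1,1]^m$ to a Hilbert space and $\tau\neq0$, then
\begin{equation}\label{eq:planch}
\E_u\big\lVert\E_v\,\varphi(v)e^{i\tau u\cdot v}\big\rVert^2\leq\Big(\frac{\pi}{2|\tau|}\Big)^m\E_v\norm{\varphi(v)}^2,
\end{equation}
with $u,v$ uniform in $[-1,1]^m$. To see this, extend the integral in $u$ to $\R^m$ and apply Plancherel's theorem. Taking Fourier transforms in the first argument gives
\[
\widehat{A_0}(\xi)=\E_{x'}\widehat A(\xi,x,x')e^{-i\xi\cdot U'x'},\qquad
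\widehat{B_0}(\xi)=\E_U\widehat B(\xi,U,U')e^{i\xi\cdot Ux}.
\]
Choose $j$ with $|\xi_j|=\norm{\xi}_\infty$. For $A_0$, fix $x$ and all rows of $U'$ except the $j$-th, and apply \eqref{eq:planch} with $u$ equal to that row and $v=x'$. For $B_0$, use Jensen's inequality to move the expectation over the other rows of $U$ outside the squared norm. Those rows then contribute only a scalar of modulus one, and \eqref{eq:planch} applies with $u=x$ and $v$ equal to the $j$-th row. Writing $\omega(\xi)=\min\{1,(2/\norm{\xi}_\infty)^m\}$, we obtain
\[
\E_{x,U'}\norm{\widehat{A_0}(\xi)}^2\leq\omega(\xi)\,\E\norm{\widehat A(\xi,x,x')}^2,
\]
and the corresponding inequality for $B_0$.

Since $m=2k+d+1$, we have $\int\norm{\xi}_\infty^{2k}\omega(\xi)\,d\xi\leq C4^k$. Plancherel's theorem gives $\int\E\norm{\widehat A}^2d\xi\leq Cm^ds^2$ and $\int\E\norm{\widehat B}^2d\xi\leq Cm^{d+2\nu}$. By the Cauchy--Schwarz inequality, the bounds
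\begin{equation}\label{eq:decay}
\int\norm{\xi}_\infty^k\norm{\widehat{A_0}}\,d\xi\leq C2^km^{d/2}s,\qquad
\int\norm{\xi}_\infty^k\norm{\widehat{B_0}}\,d\xi\leq C2^km^{d/2+\nu}
\end{equation}
hold in expectation. After tripling $C$, both hold for some $(x,U')$, which we fix. The two transforms are bounded, so they are integrable by \eqref{eq:decay}. Hence $A_0,B_0$ agree almost everywhere with continuous functions, and we replace them by these. Membership in $\K$, the trace bounds and \eqref{eq:avg} persist by continuity.

Let $T_A,T_B$ be the Taylor polynomials of degree $k-1$ of $A_0,B_0$ at the origin. On $hQ$, the Taylor remainder of $e^{i\xi\cdot y}$ is at most $(dh\norm{\xi}_\infty)^k/k!$. Also $(2d)^k/k!\leq e^{2d}$. So Fourier inversion and \eqref{eq:decay} give, on $hQ$,
\[
\norm{A_0-T_A}\leq\alpha:=Cm^{d/2}sh^k,\qquad\norm{B_0-T_B}\leq\beta:=Cm^{d/2+\nu}h^k.
\]
Thus $T_A+\alpha I$ is block diagonal and $A_0\preceq T_A+\alpha I\preceq A_0+2\alpha I$. The same holds for $T_B+\beta I$ with $B_0$ and $\beta$. The inner product of these two matrices differs from $\ip{A_0}{B_0}$ by at most
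\[
2\alpha\tr B_0+2\beta\tr A_0+4s\alpha\beta\leq Cm^{d+\nu}(w+w^2).
\]
As $f$ is homogeneous, $h^{-\nu}(T_A(hy)+\alpha I)$ and $T_B(hz)+\beta I$ are the required factors.
\end{proof}

\section{Polynomial Factorizations}\label{sec:poly}
We next show that a polynomial factorization cannot be accurate. We begin with a statement about polynomials of fixed degree.

\begin{lemma}\label{lem:compact}
Let $f$ be a nonnegative quartic form that is not a sum of squares. There is $\theta>0$ such that no polynomial $F(y,z)$ of degree at most four has all of the following properties.
\begin{enumerate}[label=(\alph*)]
\item $-\theta\leq F(y,z)\leq f(y-z)+\theta$ on $Q\times Q$.
\item The coefficients of degree four of $F(0,z)$ are within $\theta$ of those of $f(z)$.
\item On $Q$, $F(y,0)$ is within $\theta$ of a sum of squares of polynomials of degree at most four.
\end{enumerate}
\end{lemma}
\begin{proof}
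Otherwise, take such polynomials for a sequence $\theta\to0$. By (a), a subsequence converges to some $F$ with $0\leq F(y,z)\leq f(y-z)$ on $Q\times Q$. Write $F$ in the variables $t=y-z$ and $z$. For every interior point $z$ we have $F=O(\norm{t}^4)$, so $F$ has no terms of degree less than four in $t$. Since its total degree is at most four, $F$ is a quartic form in $t$ alone. By (b), this form is $f$. The cone of sums of squares of degree at most eight is closed, so (c) makes $f$ a sum of squares. This is a contradiction.
\end{proof}

The order of the matrices plays no role in the next theorem.

\begin{theorem}\label{theo:rigid}
Let $k\geq2$, and let $A,B$ be symmetric matrix polynomials of degree at most $k$ that are positive semidefinite on $Q$. Suppose $|\ip{A(y)}{B(z)}-f(y-z)|\leq\eta$ on $Q\times Q$. Then $\eta\geq k^{-C}$ in each of the following cases:
\begin{enumerate}[label=(\roman*)]
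\item $f$ is a nonnegative quartic form that is not a sum of squares;
\item $d=1$, $f(t)=t^2$, and $A,B$ are diagonal.
\end{enumerate}
\end{theorem}
\begin{proof}
We may assume $\eta\leq1$. Restrict both factors to the range of the mean of $A$ on $Q$. Then apply a congruence to $A$, and the inverse congruence to $B$, so that this mean is $I$. The inner products are unchanged and diagonal matrices stay diagonal. Applying \eqref{eq:nik} to $v^TA(y)v$ shows that $A(y)\preceq(k+1)^{2d}I$. Averaging the hypothesis over $y$ shows that $\tr B(z)\leq C$. By Markov's inequality, there is $N=k^C\geq2$ that bounds, on $Q$, all derivatives of order at most five of $A$ in the operator norm and of $B$ in the trace norm.

$(i)$ For $0<\lambda\leq1$, let
\[
G(y)=A(y)\,(A(y)+\lambda I)^{-1/2},\qquad H(y,z)=\ip{G(y)^2}{B(z)}.
\]
Since $A-G^2=\lambda A(A+\lambda I)^{-1}$, we have
\begin{equation}\label{eq:G}
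0\preceq A-G^2\preceq\lambda I,\qquad 0\leq H(y,z)\leq f(y-z)+\eta.
\end{equation}
Moreover $H(y,0)=\norm{v(y)}_F^2$, where $v(y)=G(y)B(0)^{1/2}$.

Recall that $(A+\lambda I)^{-1/2}=\frac2\pi\int_0^\infty(A+(\lambda+u^2)I)^{-1}du$. A derivative of order at most five of the integrand has operator norm at most $C(N/\lambda)^5(\lambda+u^2)^{-1}$. It follows that the derivatives of order at most five of $H$, and those of $v$ in the Frobenius norm, are bounded by some $W=(N/\lambda)^C$.

Let $T$ be the Taylor polynomial of degree four of $H$ at $(0,0)$. For $0<\delta\leq1$, put $F(y,z)=\delta^{-4}T(\delta y,\delta z)$. On $Q\times Q$, it differs from $\delta^{-4}H(\delta y,\delta z)$ by at most $CW\delta$. We go through the properties in Lemma \ref{lem:compact}.

By \eqref{eq:G}, property (a) holds with tolerance $CW\delta+\eta\delta^{-4}$. For (b), write
\[
H(0,z)-f(z)=\big(\ip{A(0)}{B(z)}-f(-z)\big)-\ip{A(0)-G(0)^2}{B(z)}.
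\]
The fourth derivatives of the first term are at most $Ck^8\eta$, by Markov's inequality. Those of the second are at most $\lambda N$, by \eqref{eq:G}. As $F$ and $T$ have the same terms of degree four, (b) holds with tolerance $Ck^8\eta+\lambda N$. For (c), let $v_4$ be the Taylor polynomial of degree four of $v$. Then $\delta^{-4}\norm{v_4(\delta y)}_F^2$ is a sum of squares within $CW^2\delta$ of $F(y,0)$.

Let $\theta\leq1$ be given by Lemma \ref{lem:compact}. Choose $\lambda=\theta/(2N)$ and then $\delta=\theta/(2CW^2)$. Both are at least an inverse power of $k$. One of the three properties must fail, so $\eta\delta^{-4}>\theta/2$ or $Ck^8\eta>\theta/2$. In both cases $\eta\geq k^{-C}$.

$(ii)$ Let $a_i,b_i$ be the diagonal entries and $\phi_i(z)=a_i(z)b_i(z)$. Since $f(0)=0$, we have $\sum_i|\phi_i|\leq\eta$ on $Q$. Markov's inequality bounds $\sum_i|\phi_i'|$ and $\sum_i|\phi_i''|$ by $16k^4\eta$. The identity
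\[
a_i^3b_i''=a_i^2\phi_i''-2a_ia_i'\phi_i'+\big(2(a_i')^2-a_ia_i''\big)\phi_i
\]
now gives $\sum_i|a_i^3b_i''|\leq CN^2k^4\eta$. Apply Markov's inequality to $\ip{A(0)}{B(z)}-z^2$, and split the indices according to whether $a_i(0)\leq1/N$. We get
\[
2-k^4\eta\leq\sum_ia_i(0)b_i''(0)\leq1+N^2\sum_i|a_i(0)^3b_i''(0)|\leq1+CN^4k^4\eta.
\]
Hence $\eta\geq k^{-C}$.
\end{proof}

\section{Lower bounds, distance to polyhedrality and tightness}\label{sec:main}
\subsection{Bounds with exponent proportional to the dimension}
Putting the two phases together gives our main result.

\begin{theorem}\label{theo:main}
There is an absolute constant $C$ for which the following hold.
\begin{enumerate}[label=(\roman*)]
\item Let $n\geq41$. If an $\eps$-approximation of $\Pc_n$ or of $\Wc_n$ has a semidefinite lift of size $s$, then $s\geq(n^C\eps)^{-(n-40)/16}$.
\item Let $n\geq18$. If an $\eps$-approximation of $\PSD{n}$ has a polyhedral lift of size $s$, then $s\geq(n^C\eps)^{-(n-17)/8}$.
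\end{enumerate}
\end{theorem}
\begin{proof}
For $(i)$, let $f$ be the form \eqref{eq:choi}, so that $d=6$ and $\nu=4$, and let $k=\lfloor(n-21)/4\rfloor$. For $(ii)$, let $f(t)=t^2$, so that $d=1$ and $\nu=2$, and let $k=\lfloor(n-6)/4\rfloor$. In both cases $k\geq\nu+1$ and $1+d+2m\leq n$, where $m=2k+d+1$.

We first find $M_k$ among the values $g(p)$. To $p=(y,x,x')$ associate $u_p=(1,y,x,x',0)\in\R^n$. To $q=(z,U,U')$ associate the linear map
\[
L_q(u_0,y,x,x',\cdot)=y-u_0z+Ux+U'x'.
\]
The form $g_q=f\circ L_q$ belongs to $\Pc_n$ in case $(i)$ and to $\PSD{n}$ in case $(ii)$, and
\[
M_k(p,q)=\norm{u_p}^\nu\,g_q(u_p/\norm{u_p}).
\]
For $\Wc_n$, extend \eqref{eq:choi} to complex vectors by using $|a_i|^2|b_j|^2$ in the first two sums and $a_i\bar a_jb_i\bar b_j$ in the third. The extension is at least $f(|a|,|b|)$, so it is nonnegative. Substitute the first three coordinates of $L_qu$ for $a$ and the last three of $L_qv$ for $b$. This gives an element of $\Wc_n$ that equals $g_q(u)$ when $u=v$ is real.

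In all cases, $\norm{u_p}$ and the supremum norms of these functions are bounded by a power of $n$. By Proposition \ref{prop:fact}(ii) and (iii), $M_k$ has a simple $\K$-factorization with error $\eta=n^{C_1}\eps$, for an absolute constant $C_1$.

Let $C_0$ be the exponent in Theorem \ref{theo:rigid} and define $h$ by $h^\nu=2k^{C_0}\eta$. We may assume $h\leq1$, since otherwise the claimed bounds are below $1$ once $C$ is large. Proposition \ref{prop:smooth} and Theorem \ref{theo:rigid} give
\[
2\eta=h^\nu k^{-C_0}\leq\eta+Cm^{d+\nu}(w+w^2),\qquad w=sh^k.
\]
So $w\geq n^{-C}\eta$, that is, $s\geq n^{-C}\eta\,(2k^{C_0}\eta)^{-k/\nu}$. Since $k/\nu-1\geq1/\nu$, a larger absolute constant gives
\[
s\geq(n^C\eps)^{-(k/\nu-1)}.
\]
We may assume $n^C\eps<1$. It remains to note that $k/\nu-1$ is at least $(n-40)/16$ in case $(i)$ and at least $(n-17)/8$ in case $(ii)$.
\end{proof}

\begin{remark}
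A cone is an $\eps$-approximation of itself for every $\eps$. So for $n\geq41$, item $(i)$ contains the theorems of Scheiderer \cite{Scheiderer} on $\Pc_n$ and of Fawzi \cite{FawziSep} on separable states.
\end{remark}

\subsection{Lowering the distance to polyhedrality by one}
Here $n\geq3$ is fixed, $b=n-1$, and constants may depend on $n$. We have no spare variables to average over, so we argue differently. The exact proofs in \cite{Fawzi19,Averkov,Saunderson} use that a proper face of $\PSD{b}$ is determined by $b-1$ elements of any set that generates it. We need a robust form of this fact. It comes from removing outliers, in the manner of Dunagan and Vempala \cite{DV}.

\begin{lemma}\label{lem:trim}
Let $\eps,\gamma\in(0,1)$, $J=\lceil b\log_2(n/\eps)\rceil+1$ and $\gamma'=\gamma/(2J)$. Let $X$ be a random $b\times b$ matrix with finitely many values, all satisfying $X\succeq\eps I$ and $\tr X\leq n$. There is a matrix $\Sigma$ with $\eps\leq\lambda_{\min}(\Sigma)\leq n$ such that, for a constant $C_1$ depending only on $n$:
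\begin{enumerate}[label=(\roman*)]
\item $X\preceq\Sigma$ with probability at least $1-\gamma/2$;
\item if $B\succeq0$ and $\ip{X}{B}\leq\beta$ almost surely, then $\ip{\Sigma}{B}\leq C_1\beta$;
\item if $\lambda\leq\lambda_{\min}(\Sigma)\leq2\lambda$ and $X_1,\dots,X_{b-1}$ are independent copies of $X$, then with probability at least $(\gamma')^{b-1}$,
\[
C_1^{-1}\Sigma\preceq\lambda I+X_1+\dots+X_{b-1}\preceq C_1\Sigma.
\]
\end{enumerate}
For a fixed set of values, $\Sigma$ can be taken to be a Borel function of the law of $X$.
\end{lemma}
\begin{proof}
Say that $X$ is \emph{inside} $\Sigma$ if $\tr(\Sigma^{-1}X)\leq1$. This implies $X\preceq\Sigma$. Let $\kappa=2^{-b-1}$. We look for $\Sigma$ such that
\begin{equation}\label{eq:spread}
\Pr\big[X\text{ is inside }\Sigma\text{ and }v^TXv\geq\kappa\,v^T\Sigma v\big]\geq\gamma'\qquad\text{for all }v\neq0.
\end{equation}
Start with $\Sigma=nI$, so that $X$ is always inside. If \eqref{eq:spread} fails for $v$, replace $\Sigma^{-1}$ by
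\[
\frac12\Big(\Sigma^{-1}+\frac{vv^T}{\kappa\,v^T\Sigma v}\Big).
\]
A value that was inside and had $v^TXv<\kappa v^T\Sigma v$ stays inside. So the probability of being inside drops by less than $\gamma'$, while $\det\Sigma$ is multiplied by $2^b/(1+1/\kappa)\leq1/2$. After $J$ steps some value would still be inside, forcing $\Sigma\succeq\eps I$, although $\det\Sigma<\eps^b$. Hence the process stops earlier. The final $\Sigma$ satisfies \eqref{eq:spread}, item $(i)$, $\Sigma\succeq\eps I$ and $\det\Sigma\leq n^b$. The vectors violating \eqref{eq:spread} form an open set, so we may always use the first rational one in a fixed enumeration. This makes $\Sigma$ Borel.

For the other items, apply a congruence taking $\Sigma$ to $I$. If $v$ is a unit eigenvector for the largest eigenvalue of $B$, then \eqref{eq:spread} gives $\kappa\lambda_{\max}(B)\leq\beta$. This proves $(ii)$.

In $(iii)$, the matrix $\lambda I$ becomes some $X_0\preceq I$, and $X_0\succeq w_0w_0^T$ for a vector with $\norm{w_0}^2\geq1/2$. Given $w_0,\dots,w_{j-1}$, choose a unit vector $v$ orthogonal to them. With conditional probability at least $\gamma'$ we have $X_j\preceq I$ and $v^TX_jv\geq\kappa$. Then $w_j=X_jv/\sqrt{v^TX_jv}$ satisfies $w_jw_j^T\preceq X_j$ and $\ip{w_j}{v}\geq\sqrt\kappa$. If all $b-1$ steps succeed, then $X_0+\dots+X_{b-1}\preceq bI$, and the determinant of this sum is at least $\det(w_0,\dots,w_{b-1})^2\geq\kappa^{b-1}/2$. This bounds its smallest eigenvalue from below.
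\end{proof}

\begin{theorem}\label{theo:blocks}
Let $n\geq3$. Suppose an $\eps$-approximation of $\PSD{n}$ has a lift to a product of $r$ semidefinite cones, each with distance to polyhedrality smaller than $\distP(\PSD{n})$. Then
\[
r\geq c_n\,\eps^{-1/(6n^2)},
\]
where $c_n>0$ depends only on $n$. If nonnegative orthants and Lorentz cones are also allowed, the bound holds for the total dimension of the product.
\end{theorem}
\begin{proof}
A Lorentz cone of dimension $j\geq3$ has a lift to $j-2$ copies of $\PSD{2}$, and smaller semidefinite cones are faces of $\PSD{b}$. So we may assume $\K=(\PSD{b})^r$. We may also assume $\eps\leq1/n$. Below, $p$ and $q$ are unit vectors, $|Y|$ is the normalized measure of a subset of the sphere, and $R_t\varphi(q)$ is the mean of $\varphi$ on $\{p\mid p\cdot q=t\}$.

\emph{Choice of a block.} Apply Proposition \ref{prop:fact} to the forms $(p\cdot q)^2$, which have mean $1/n$. We obtain simple factors with
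\[
\Big|\sum_{i=1}^r\ip{A_i(p)}{B_i(q)}-(p\cdot q)^2\Big|\leq2\eps.
\]
Let $\delta^2=\Gamma r\eps$, where $\Gamma\geq4$ is a constant to be chosen. If $\delta>1/2$ we are done. Otherwise, take a uniform pair with $p\cdot q=\delta$. The sum is at least $\delta^2/2$, so for some $i$ we have $\ip{A_i(p)}{B_i(q)}\geq\Gamma\eps/2$ with probability at least $1/r$.

Rescale this block so that $\tr A_i\leq b$ and $\tr B_i\leq2$. Put $A=A_i+\eps I$, $B=B_i$ and $\gamma=1/(2r)$. Then $\tr A\leq n$, and $\ip{A(p)}{B(q)}\leq4\eps$ whenever $p\perp q$. There is a set $Z$ with $|Z|\geq\gamma$ such that
\begin{equation}\label{eq:Z}
\Pr_{p\cdot q=\delta}\big[\ip{A(p)}{B(q)}\geq\Gamma\eps/2\big]\geq\gamma\qquad\text{for every }q\in Z.
\end{equation}
Let $\Sigma(q)$ be given by Lemma \ref{lem:trim} for $X=A(p)$, with $p$ uniform in $q^\perp$. At most $J$ intervals $[\lambda,2\lambda]$ cover $[\eps,n]$. So, for one $\lambda$, the set $Z'$ of those $q\in Z$ with $\lambda\leq\lambda_{\min}(\Sigma(q))\leq2\lambda$ has measure at least $\gamma'$.

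\emph{Many of the matrices $\Sigma(q)$ are comparable.} Choose $q$ uniformly, and then $p_1,\dots,p_{n-2}$ independently and uniformly in $q^\perp$. Given these points, $q$ is uniform on the great circle orthogonal to them. Let $q'$ be an independent uniform point of the same circle. Consider the event that $q\in Z'$ and
\[
C_1^{-1}\Sigma(q)\preceq\lambda I+\sum_jA(p_j)\preceq C_1\Sigma(q).
\]
By Lemma \ref{lem:trim}(iii), it has probability at least $(\gamma')^b$. By the Cauchy--Schwarz inequality, it holds for both $q$ and $q'$ with probability at least $(\gamma')^{2b}$. Therefore there is $q_0$ such that the set
\[
Y=\{q'\in Z\mid C_1^{-2}\Sigma(q_0)\preceq\Sigma(q')\preceq C_1^2\Sigma(q_0)\}
\]
satisfies $\Pr[q'\in Y\mid q=q_0]\geq(\gamma')^{2b}$.

Given $q=q_0$, the law of $q'$ is invariant under the orthogonal maps fixing $q_0$, and its angle $\psi$ with $q_0$ is uniform. Its density is thus a constant times $(\sin\psi)^{-(b-1)}$. Treating the region $\sin\psi<\rho$ separately, we see that $(\gamma')^{2b}\leq C(\rho+\rho^{1-b}|Y|)$ for all $\rho>0$. Optimizing $\rho$ gives
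\begin{equation}\label{eq:Y}
|Y|\geq c\,(\gamma')^{2b^2}.
\end{equation}

\emph{Comparison of parallel sections.} Let $S=\{p\mid A(p)\not\preceq C_1^2\Sigma(q_0)\}$ and let $q\in Y$. By Lemma \ref{lem:trim}(i), $R_0\mathbf{1}_S(q)\leq\gamma/2$. If $p\notin S$, then $A(p)\preceq C_1^4\Sigma(q)$, so Lemma \ref{lem:trim}(ii) gives $\ip{A(p)}{B(q)}\leq4C_1^5\eps$. Take $\Gamma>8C_1^5$. Then \eqref{eq:Z} implies $R_\delta\mathbf{1}_S(q)\geq\gamma$. Consequently,
\begin{equation}\label{eq:radon}
\norm{(R_\delta-R_0)\mathbf{1}_S}_{L^2}^2\geq|Y|\gamma^2/4.
\end{equation}

On spherical harmonics of degree $j$, the operator $R_t$ is multiplication by the Gegenbauer polynomial
\[
G_j(t)=\E\big(t+i\sqrt{1-t^2}\,w_1\big)^j,
\]
where $w$ is uniform on the unit sphere of $\R^{n-1}$, see \cite{Muller}. As $n\geq3$, for $0\leq t\leq1/2$ and $j\geq1$ we have
\[
|G_j(t)|\leq\E\big(1-\tfrac34(1-w_1^2)\big)^{j/2}\leq Cj^{-1/2}.
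\]
Since $|G_j|\leq1$ on $[-1,1]$, Bernstein's inequality \cite{BE} also gives $|G_j'(t)|\leq2j$ for these $t$. So the norm of $R_\delta-R_0$ on $L^2$ is at most $C\sup_j\min\{j\delta,j^{-1/2}\}\leq C\delta^{1/3}$.

Combining this with \eqref{eq:Y} and \eqref{eq:radon}, we get $(r\eps)^{1/3}\geq c\,(rJ)^{-2b^2-2}$. Hence $(rJ)^{6b^2+7}\geq c/\eps$. The theorem follows because $J=O(\log(1/\eps))$ and $6b^2+7<6n^2$.
\end{proof}

The estimate $|G_j(t)|\leq Cj^{-1/2}$ is false for $n=2$. This is as it should be, because $\PSD{2}$ is a Lorentz cone.

\subsection{Tightness of the bounds}
The following standard construction shows that Theorem \ref{theo:main} is tight up to a constant factor in the exponent.

\begin{proposition}\label{prop:net}
There is an absolute constant $C$ such that, for $n\geq2$, the cones $\PSD{n}$ and $\Pc_n$ have $\eps$-approximations defined by $(n^C/\eps)^{(n-1)/2}$ linear inequalities. For $\Wc_n$, $(n^C/\eps)^{2n-1}$ inequalities suffice.
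\end{proposition}
\begin{proof}
Let $\delta^2=\eps/(32D)$ and let $\Cc'\supseteq\Cc$ consist of the $g$ that are nonnegative on a geodesic $\delta$-net of $\Omega$. A net of the stated size exists, since $\Omega$ is a sphere of dimension $n-1$ or a product of two spheres of dimension $2n-1$.

Let $g\in\Cc'$. By Bernstein's inequality, its second derivative along a geodesic is at most $16\norm{g}_\infty$. Expanding at a minimizer gives $\min g\geq-8\delta^2\norm{g}_\infty$. Applying \eqref{eq:mean} to $g+8\delta^2\norm{g}_\infty$, we find $\norm{g}_\infty\leq2D\bar g$. Therefore $g+\eps\bar g\in\Cc$.
\end{proof}

So in the cases covered by Theorem \ref{theo:main}, the optimal size is $(1/\eps)^{\Theta(n)}$ for all $\eps\leq n^{-2C}$. For polyhedral lifts of $\PSD{n}$ with $3\leq n\leq17$, the entry in Table \ref{table} follows from Theorem \ref{theo:blocks}.

We have not determined the exact exponents, and the exponent in Theorem \ref{theo:blocks} is probably far from optimal. Theorem \ref{theo:main} also leaves open the smallest cones of forms without exact lifts, such as ternary sextics and quaternary quartics.

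\section{Applications}\label{sec:app}
\subsection{Convergence of semidefinite hierarchies}
Let $V$ be the space underlying $\Pc_n$ or $\Wc_n$. A \emph{relaxation} of the problem of minimizing $g\in V$ over $\Omega$ is a set $\mathcal{R}$ of linear functionals $\phi$ on $V$ with $\phi(1)=1$ that contains all point evaluations. It does not depend on $g$. The moment--sum-of-squares relaxations and the Doherty--Parrilo--Spedalieri relaxations of separability are examples. For fixed $n$, both reach accuracy $\eps$ with size $(1/\eps)^{O(n)}$, see Fang and Fawzi \cite{FF}. This is optimal among all semidefinite relaxations, up to the constant in the exponent.

\begin{corollary}
Let $n\geq41$. Suppose $\mathcal{R}$ is a relaxation described by linear equations and a linear matrix inequality of order $s$, with any number of auxiliary variables. If
\[
\inf_{\phi\in\mathcal{R}}\phi(g)\geq\min_\Omega g-\eps\norm{g}_\infty\qquad\text{for all }g\in V,
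\]
then $s+1\geq(n^C\eps)^{-(n-40)/16}$, where $C$ is an absolute constant.
\end{corollary}
\begin{proof}
We may assume $D\eps\leq1$. The hypothesis makes $\mathcal{R}$ bounded, so homogenizing its description gives a lift of size $s+1$ of the cone it generates. The dual cone $\Cc'$ has a lift of the same size and is contained in $\Cc$. By \eqref{eq:mean}, it contains $g+D\eps\bar g$ for every $g\in\Cc$. Apply Theorem \ref{theo:main} with accuracy $D\eps$.
\end{proof}

\subsection{Explicit polyhedral cones without small lifts}
A dimension count shows that generic polytopes of fixed dimension have no small semidefinite lifts \cite{GRT}. Theorem \ref{theo:main} provides explicit examples, whose lifts have size at least a power of the number of generators.

\begin{corollary}
Fix $n\geq41$. Consider the cone generated by the tensors $x^{\otimes4}$, where $x$ ranges over the $(2q+1)^n$ integer points of $[-q,q]^n$. Every semidefinite lift of it has size at least $c_n\,q^{(n-40)/8}$, where $c_n>0$ depends only on $n$.
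\end{corollary}
\begin{proof}
The directions of these points form an $O(1/q)$-net of the sphere. By the proof of Proposition \ref{prop:net}, for large $q$ the dual cone is an $O(1/q^2)$-approximation of $\Pc_n$. The result follows from Proposition \ref{prop:fact}(i) and Theorem \ref{theo:main}.
\end{proof}

{\small
\begin{thebibliography}{99}
\bibitem{Averkov} G. Averkov. Optimal size of linear matrix inequalities in semidefinite approaches to polynomial optimization. \emph{SIAM J. Appl. Algebra Geom.} 3, 2019.
\bibitem{BN} A. Ben-Tal and A. Nemirovski. On polyhedral approximations of the second-order cone. \emph{Math. Oper. Res.} 26, 2001.
\bibitem{BKT} M. Bodirsky, M. Kummer and A. Thom. Spectrahedral shadows and completely positive maps on real closed fields. arXiv preprint, 2022.
\bibitem{BE} P. Borwein and T. Erd\'elyi. \emph{Polynomials and Polynomial Inequalities}. Springer, 1995.
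\bibitem{BFPS} G. Braun, S. Fiorini, S. Pokutta and D. Steurer. Approximation limits of linear programs (beyond hierarchies). \emph{Math. Oper. Res.} 40, 2015.
\bibitem{BDP} J. Bri\"et, D. Dadush and S. Pokutta. On the existence of 0/1 polytopes with high semidefinite extension complexity. \emph{Math. Program.} 153, 2015.
\bibitem{Choi} M.-D. Choi. Positive semidefinite biquadratic forms. \emph{Linear Algebra Appl.} 12, 1975.
\bibitem{DV} J. Dunagan and S. Vempala. Optimal outlier removal in high-dimensional spaces. \emph{J. Comput. System Sci.} 68, 2004.
\bibitem{FF} K. Fang and H. Fawzi. The sum-of-squares hierarchy on the sphere and applications in quantum information theory. \emph{Math. Program.} 190, 2021.
\bibitem{Fawzi19} H. Fawzi. On representing the positive semidefinite cone using the second-order cone. \emph{Math. Program.} 175, 2019.
\bibitem{FawziPoly} H. Fawzi. On polyhedral approximations of the positive semidefinite cone. \emph{Math. Oper. Res.} 46, 2021.
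\bibitem{FawziSep} H. Fawzi. The set of separable states has no finite semidefinite representation except in dimension $3\times2$. \emph{Comm. Math. Phys.} 386, 2021.
\bibitem{GPT} J. Gouveia, P. A. Parrilo and R. R. Thomas. Lifts of convex sets and cone factorizations. \emph{Math. Oper. Res.} 38, 2013.
\bibitem{GRT} J. Gouveia, R. Z. Robinson and R. R. Thomas. Worst-case results for positive semidefinite rank. \emph{Math. Program.} 153, 2015.
\bibitem{HNW} A. W. Harrow, A. Natarajan and X. Wu. Limitations of semidefinite programs for separable states and entangled games. \emph{Comm. Math. Phys.} 366, 2019.
\bibitem{HHL} H. Hatami, K. Hosseini and S. Lovett. Sign-rank vs.\ discrepancy. \emph{Theory Comput.} 18, 2022.
\bibitem{KMR} P. K. Kothari, R. Meka and P. Raghavendra. Approximating rectangles by juntas and weakly-exponential lower bounds for LP relaxations of CSPs. \emph{STOC}, 2017.
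\bibitem{LRS} J. R. Lee, P. Raghavendra and D. Steurer. Lower bounds on the size of semidefinite programming relaxations. \emph{STOC}, 2015.
\bibitem{LMT} B. F. Louren\c{c}o, M. Muramatsu and T. Tsuchiya. Facial reduction and partial polyhedrality. \emph{SIAM J. Optim.} 28, 2018.
\bibitem{Muller} C. M\"uller. \emph{Spherical Harmonics}. Springer, 1966.
\bibitem{OpenAI} OpenAI. Hyperbolicity cones without semidefinite lifts. Preprint, github.com/openai/math, 2026.
\bibitem{Rock} R. T. Rockafellar. \emph{Convex Analysis}. Princeton University Press, 1970.
\bibitem{Saunderson} J. Saunderson. Limitations on the expressive power of convex cones without long chains of faces. \emph{SIAM J. Optim.} 30, 2020.
\bibitem{Scheiderer} C. Scheiderer. Spectrahedral shadows. \emph{SIAM J. Appl. Algebra Geom.} 2, 2018.
\bibitem{SP} D. Song and P. A. Parrilo. On approximations of the PSD cone by a polynomial number of smaller-sized PSD cones. \emph{Math. Program.} 198, 2023.
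\bibitem{Sturm} J. F. Sturm. Error bounds for linear matrix inequalities. \emph{SIAM J. Optim.} 10, 2000.
\bibitem{Yannakakis} M. Yannakakis. Expressing combinatorial optimization problems by linear programs. \emph{J. Comput. System Sci.} 43, 1991.
\end{thebibliography}
}

\appendix
\section{Lifts and Factorizations}\label{app:fact}
\begin{proof}[Proof of Proposition \ref{prop:fact}]
Let $\Lc$ define a $\K$-lift of $\Cc'$. We first apply facial reduction. Let $\Fc$ be the smallest face of $\K$ containing every $X\in\K$ that occurs in a pair $(g,X)\in\Lc$. Then $\Lc$ meets the relative interior of $V\times\Fc$. By \cite[Corollary 16.4.2]{Rock},
\[
\big(\Lc\cap(V\times\Fc)\big)^*=\Lc^\perp+(\{0\}\times\Fc^*).
\]
For a face of a product of semidefinite cones, $\Fc^*=\K+\Fc^\perp$. So $\phi\in(\Cc')^*$ if and only if there is $A\in\K$ with $(\phi,-A)\in\Lc^\perp+(\{0\}\times\Fc^\perp)$. This proves $(i)$. For such an $A$ we have $\phi(g)=\ip{A}{X}$ whenever $(g,X)\in\Lc$ and $X\in\K$.

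For $(ii)$, the functional $g\mapsto g(p)+\eps\bar g$ belongs to $(\Cc')^*$. Let $A(p)$ be a matrix associated with it as above, and choose $B(g)\in\K$ with $(g+\eps\bar g,B(g))\in\Lc$. Their inner product is $g(p)+\eps\bar g+\eps(1+\eps)\bar g$.

For $(iii)$, partition each space into finitely many Borel sets so that the function varies by at most $\eta$ on each product of parts. On each part, replace the factor by its value at one point.

For $(iv)$, restrict each block to the span of the ranges of the corresponding blocks of $A$. Let $\Sigma$ maximize the determinant on the convex hull of the values of $A$. Then $\Sigma\succ0$, and optimality gives $\tr(\Sigma^{-1}A)\leq s$ for every value of $A$. Also $\ip{\Sigma}{B}\leq R$. Take $\Sigma^{-1/2}A\Sigma^{-1/2}$ and $\Sigma^{1/2}B\Sigma^{1/2}$, padded with zeros.
\end{proof}

\section{An Example: the Completely Positive Cone}\label{app:cp}
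The cone $\mathcal{CP}^n$, generated by the matrices $xx^T$ with $x\in\R^n_+$, has no exact semidefinite lift when $n\geq5$ \cite{BKT}. It is nevertheless easy to approximate.

\begin{proposition}
Fix $n$ and let $\eps\leq1/2$. There is a cone $\Cc'\subseteq\mathcal{CP}^n$, with a semidefinite lift of size $O(\log^n(1/\eps))$, such that every $X\in\mathcal{CP}^n$ is within $\eps\tr X$ of $\Cc'$.
\end{proposition}
\begin{proof}
Let $\mathcal{E}$ be the cone of matrices $U$ for which there are $\sigma$ and $u$ with
\[
\begin{pmatrix}\sigma&u^T\\u&U\end{pmatrix}\succeq0,\qquad u_i\geq\sigma,\qquad U_{ii}-2u_i+\sigma\leq\sigma/n\qquad(1\leq i\leq n).
\]
We claim that $\mathcal{E}\subseteq\mathcal{CP}^n$. If $\sigma=0$, then $U=0$. If $\sigma=1$, then $U-uu^T$ is positive semidefinite with diagonal entries at most $1/n$. Write it as $\sum_{j=1}^nv_jv_j^T$. The $2n$ vectors $u\pm\sqrt n\,v_j$ are nonnegative, and $U$ is the average of their outer products. This proves the claim.

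Let $\rho=1+1/\sqrt n$. For a positive vector $w$, the cone $\diag(w)\,\mathcal{E}\diag(w)$ lies in $\mathcal{CP}^n$ and contains $xx^T$ whenever $w\leq x\leq\rho w$. Cover $[\eps/(3n),1]^n$ by $O(\log^n(1/\eps))$ such boxes, and let $\Cc'$ be the sum of the corresponding cones. If $x\geq0$ is a unit vector, raising its small entries to $\eps/(3n)$ changes $xx^T$ by at most $\eps$ in the Frobenius norm and puts it in $\Cc'$. The statement for general $X$ follows by taking nonnegative combinations.
\end{proof}
\end{document}
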